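\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\U}{\mathcal U}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dH}{\dim_{\mathcal H}}
\newcommand{\udim}{\overline{\dim}_{\mathcal M}}
\newcommand{\ldim}{\underline{\dim}_{\mathcal M}}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Intersections of sets in high dimensions: Fourier analysis and entropy}
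\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A,B\subset\R^d$ be compact Ahlfors-David regular sets of dimensions $s_A,s_B$, with $s_A+s_B\ge d$ and $s_B\ge d/2$. Eswarathasan, Iosevich and Taylor proved that the lower Minkowski dimension of $A\cap(x-gB)$, averaged over rotations $g$, is at most $s_A+s_B-d$ for all $x$ outside a set of Hausdorff dimension at most $d+1-s_A$.

We improve the bound on the exceptional set to
$$d-s_A+\frac{C}{\log\min\{s_A,d-s_A\}},$$
with $C$ absolute, and we replace lower by upper Minkowski dimension. Examples show that the main term $d-s_A$ is optimal. The same method lowers the Mattila-Sj\"olin threshold, above which a distance set contains an interval, from $\frac{d+1}2$ to $\frac d2+o(1)$ as $d\to\infty$. This is also asymptotically optimal.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Two sets in general position in $\R^d$ are expected to meet in a set whose codimension is the sum of their codimensions. The upper bound in this principle is due to Mattila (see \cite[Chapter 13]{M95}).

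\begin{theorem}\label{mattila}
Let $A,B\subset\R^d$ be Borel sets of Hausdorff dimensions $s_A,s_B$ with $\dH(A\times B)=s_A+s_B\ge d$, and let $g\in O(d)$. Then $\dH(A\cap(x-gB))\le s_A+s_B-d$ for Lebesgue almost every $x$.
\end{theorem}

Eswarathasan, Iosevich and Taylor \cite[Theorem 2.8]{EIT} showed that for regular sets, averaging in $g$ makes the set of exceptional $x$ much smaller.

\begin{theorem}\label{eit}
Let $A,B\subset\R^d$ be compact and Ahlfors-David regular, with $s_A+s_B\ge d$ and $s_B\ge\frac{d-1}2$. Then
\begin{equation}\label{eitbound}
\dH\Big\{x:\int\ldim(A\cap(x-gB))\,dg>s_A+s_B-d\Big\}\le d+1-s_A.
\end{equation}
\end{theorem}

In \cite{EIT} the bound is stated for all $s_B$, but for $s_B<\frac{d-1}2$ the argument there gives $2(d-s_B)-s_A$ instead.

\begin{problem}
Find the smallest number that can replace $d+1-s_A$ in \eqref{eitbound}.
\end{problem}

The difficulty is already present when $B$ is a sphere. Theorem \ref{eit} then comes down to Falconer's estimate \cite{F85},
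\begin{equation}\label{falconer}
\mu\times\nu\,\{(x,y):1\le|x-y|\le1+\delta\}\lesssim\delta,
\end{equation}
for measures whose Frostman exponents add up to more than $d+1$. The same mechanism gives the theorem of Mattila and Sj\"olin \cite{MS} that the distances of a compact set of dimension greater than $\frac{d+1}2$ fill an interval. That threshold has not been improved; see the recent account in \cite{PP26}.

The exponent $d+1$ in \eqref{falconer} is sharp for $d=2,3$. It is sharp in every dimension if the sphere is replaced by a suitable smooth convex surface of non-vanishing curvature; see Iosevich and Senger \cite{IS}, where the Euclidean case $d\ge4$ is left open. Thus the decay of the Fourier transform of the sphere cannot by itself improve \eqref{eitbound}. Falconer's distance conjecture was recently proved by OpenAI \cite{OAI}, and Burstein, Iosevich and Yavicoli \cite{BIY} obtained a distance measure in $L^p$ for some $p>1$. These results do not control a prescribed distance, which is what \eqref{falconer} requires.

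This paper has three goals:
\begin{itemize}
\item To replace $d+1-s_A$ in \eqref{eitbound} by $d-s_A+o(1)$ when $s_A$ and $d-s_A$ are large, uniformly in the regularity constants and for upper Minkowski dimension.
\item To show that the main term $d-s_A$ cannot be lowered.
\item To prove \eqref{falconer} and the Mattila-Sj\"olin theorem at the threshold $\frac d2+o(1)$, with no regularity assumption.
\end{itemize}

\subsection{Notation}
\begin{itemize}
\item $C$ denotes an absolute constant, in particular one independent of $d$. It may change from line to line.
\item The constants implicit in $\lesssim$, $O(\cdot)$ and $o(\cdot)$ may depend on $d$, on fixed exponents and on the Frostman and regularity constants, but not on the scale.
\item $|S|$ is Lebesgue measure, $\|\mu\|$ is total mass and $dg$ is Haar probability measure on $O(d)$.
\item $e(t)=e^{2\pi it}$ and $\widehat f(\xi)=\int f(x)e(-x\cdot\xi)\,dx$.
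\item $\mathcal N(x,g,\delta)$ is the least number of open $\delta$-balls covering $A\cap(x-gB)$.
\item $h$ is differential entropy and $I(\cdot\,;\cdot)$ is mutual information, with natural logarithms. Symmetric matrices are ordered as quadratic forms.
\end{itemize}

\section{Main results of this paper}

\begin{definition}
A measure $\mu$ is \emph{$\alpha$-Frostman} if $\mu(B(x,r))\le C_0r^\alpha$ for all $x$ and $r$. A compact set $A$ is \emph{Ahlfors-David regular} of dimension $s_A$ if $\mu_A=\mathcal H^{s_A}|_A$ satisfies $C_0^{-1}r^{s_A}\le\mu_A(B(x,r))\le C_0r^{s_A}$ for $x\in A$ and $0<r<\operatorname{diam}A$. A set is \emph{upper $\beta$-regular} if, for $r\le R$, its intersection with any $R$-ball can be covered by $C_0(R/r)^\beta$ balls of radius $r$. In each case $C_0$ is an arbitrary finite constant.
\end{definition}

An Ahlfors-David regular set $A$ is upper $s_A$-regular.

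\subsection{Intersections of rotated sets}
Let $\mathcal E(A,B)$ be the set of $x\in\R^d$ such that
$$\udim(A\cap(x-gB))>s_A+s_B-d$$
for a set of $g\in O(d)$ of positive measure. It contains the set in \eqref{eitbound}.

\begin{theorem}\label{main}
There is an absolute constant $C_*$ with the following property. Let $0<\eta<1$, and let $A,B\subset\R^d$ be compact and Ahlfors-David regular with $s_A+s_B\ge d$ and
$$\min\{s_A,d-s_A\}\ge e^{C_*/\eta}.$$
If $\mu$ is compactly supported and $\alpha$-Frostman with $\alpha+s_A>\max\{d+\eta,2(d-s_B)\}$, then for small $\delta$,
\begin{equation}\label{mainquant}
\iint\mathcal N(x,g,\delta)\,dg\,d\mu(x)\lesssim\delta^{-(s_A+s_B-d)}.
\end{equation}
If $s_B\ge d/2$, or if $0\notin B$, then
\begin{equation}\label{mainbound}
\dH\mathcal E(A,B)\le d-s_A+\eta.
\end{equation}
In all cases, \eqref{mainbound} holds for $\mathcal E(A,B)\setminus A$, and
$$\dH\mathcal E(A,B)\le\max\{d+\eta,2(d-s_B)\}-s_A.$$
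\end{theorem}

The term $d-s_A$ is optimal, even for the smaller set in \eqref{eitbound}.

\begin{theorem}\label{sharp}
Let $s\in(1,d-1)$ be a non-integer, let $\eta>0$, and let $B$ be a sphere centered at the origin. There are a compact Ahlfors-David regular set $A\subset\R^d$ with $s_A=s$ and a compact set $E$ with $\dH E\ge d-s-\eta$ such that
$$\ldim(A\cap(x-gB))>s_A+s_B-d\qquad\text{for all }x\in E,\ g\in O(d).$$
\end{theorem}

\begin{remark}
Theorem \ref{main} needs some restriction on $s_A$. Let $d-1<s_A<d$ and $0<\kappa<d-s_A$. Take regular sets $\Omega$, in a small cap of $S^{d-1}$ around $e_d$, and $T\subset[0,1]$, of dimensions $s_A-1+\kappa$ and $1-\kappa$. Then $A=\Omega+Te_d$ is regular of dimension $s_A$, and $\mathcal E(A,S^{d-1})\supset Te_d$. So \eqref{eitbound} is asymptotically sharp as $s_A\to d$.
\end{remark}

\begin{remark}
We do not determine the true size of the error term in \eqref{mainbound}. The constant $C_*$ given by the proof is large, so \eqref{mainbound} says nothing new in low dimensions.
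\end{remark}

\subsection{The distance measure}
Theorem \ref{main} rests on an estimate for
$$\mathcal D(\lambda)=\iint e\big(\lambda|x-y|^2/2\big)\,d\mu(x)\,d\nu(y).$$

\begin{theorem}\label{distance}
Let $0<\eta<1$. Let $\mu$ and $\nu$ be $\alpha$-Frostman and $\beta$-Frostman measures on the unit ball of $\R^d$, with $\alpha+\beta=d+\eta$. Assume one of the following:
\begin{itemize}
\item[(a)] $\nu$ is supported in an upper $\beta$-regular set, and $\min\{\beta,d-\beta\}\ge e^{C_*/\eta}$;
\item[(b)] $\alpha=\beta$ and $d\ge d_0(\eta)$, where $d_0(\eta)$ is sufficiently large.
\end{itemize}
Then
$$\int_\R|\mathcal D(\lambda)|\,d\lambda\lesssim\|\mu\|^{1/2}\|\nu\|^{1/2}.$$
In particular, the image of $\mu\times\nu$ under $(x,y)\mapsto|x-y|^2$ has a continuous density which obeys the same bound.
\end{theorem}

A non-zero continuous density is positive on an interval, so case (b) and Frostman's lemma give the following.

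\begin{corollary}
Let $0<\eta<1$ and $d\ge d_0(\eta)$. Then \eqref{falconer} holds for all compactly supported $\frac{d+\eta}2$-Frostman measures. If $E\subset\R^d$ is compact and $\dH E>\frac{d+\eta}2$, then $\{|x-y|:x,y\in E\}$ contains an interval.
\end{corollary}

By Falconer's lattice example \cite{F85}, no threshold below $\frac d2$ is possible.

\begin{remark}
The proof of Theorem \ref{distance} has two parts. Additive combinatorics reduces it to counting the $\tau$ for which $e(\tau|x|^2/2)$ resembles a character on an approximate group. An entropy argument then shows that there are few such $\tau$.

Several ideas come from earlier work. Additive energy was linked to fractal uncertainty principles by Dyatlov and Zahl \cite{DZ}. Lemma \ref{projection} is a Gaussian relative of Hochman's inverse theorem \cite{H14}, and its proof uses the projection method from entropic central limit theorems (see \cite{JB}). Orponen \cite{O21} and Wu \cite{W25} compare projections in nearby directions, scale by scale, to obtain bounds independent of the regularity constant; Lemma \ref{derivatives} is an infinitesimal form of that comparison. Lemma \ref{uncertainty} is a matrix form of an identity of Carlen \cite{C91}. The planar configuration behind Theorem \ref{sharp} is of the type used by Fu and Ren \cite{FR}.
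\end{remark}

\section{Proof of Theorem \ref{main}}

We assume Theorem \ref{distance} for now. Let $\mu$ be compactly supported and $\alpha$-Frostman with $\alpha+s_A\ge d+\eta$. We claim that for $0<\delta\le r$,
\begin{equation}\label{annulus}
\mu\times\mu_A\big\{(x,y):\big||x-y|-r\big|\le\delta\big\}\lesssim\frac\delta r\,r^{(\alpha+s_A)/2}.
\end{equation}
Partition $\R^d$ into cubes $Q$ of side $r$. If $x\in Q$, only $y\in5Q$ matter. Map $5Q$ into the unit ball by a similarity of ratio comparable to $1/r$. The images of $r^{-\alpha}\mu|_Q$ and $r^{-s_A}\mu_A|_{5Q}$ satisfy hypothesis (a), with exponents $d+\eta-s_A$ and $s_A$ and with uniform constants. So $Q$ contributes
$$\lesssim\frac\delta r\,r^{(\alpha+s_A)/2}\mu(Q)^{1/2}\mu_A(5Q)^{1/2}.$$
Summing by Cauchy-Schwarz gives \eqref{annulus}.

Take a maximal $\delta$-separated set of points $y_i=x-gz_i$ in $A\cap(x-gB)$. The products $B(y_i,\delta/2)\times B(z_i,\delta/2)$ are disjoint, so regularity gives
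$$\delta^{s_A+s_B}\mathcal N(x,g,\delta)\lesssim\mu_A\times\mu_B\{(y,z):|x-y-gz|<\delta\}.$$
Fix $x,y,z$ and put $r=\max\{|z|,\delta\}$. The set of $g$ with $|x-y-gz|<\delta$ has measure $\lesssim(\delta/r)^{d-1}$, and it is empty unless $||x-y|-r|\le\delta$. By \eqref{annulus},
$$\delta^{s_A+s_B}\iint\mathcal N(x,g,\delta)\,dg\,d\mu(x)\lesssim\delta^d\int\max\{|z|,\delta\}^{\frac{\alpha+s_A}2-d}\,d\mu_B(z).$$
The last integral is bounded if $\alpha+s_A>2(d-s_B)$, which proves \eqref{mainquant}. If $0\notin B$, or if the support of $\mu$ is disjoint from $A$, then for small $\delta$ only points $z$ bounded away from $0$ contribute, and this condition is not needed.

Apply \eqref{mainquant} with $\delta=2^{-j}$. By Markov's inequality and the Borel-Cantelli lemma, for almost every $(x,g)$ we have $\mathcal N(x,g,2^{-j})\le j^22^{j(s_A+s_B-d)}$ for all large $j$. Hence $\mu(\mathcal E(A,B))=0$. By compactness $\mathcal N$ is upper semi-continuous in $(x,g)$, so $\mathcal E(A,B)$ is Borel. Frostman's lemma now gives all the dimension bounds.

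\section{Proof of Theorem \ref{sharp}}

We build an example for lines in the plane and then lift it to spheres. Write $s=m+1+\sigma_0$, with $0\le m\le d-3$ an integer and $0<\sigma_0<1$. Fix a small $\kappa>0$ and then a large integer $M>1/\kappa$. Choose $\sigma<\sigma_0$ with $\sigma+\sigma\kappa/(2M)>\sigma_0$, and put $\gamma=1-\sigma-\sigma\kappa/2$.

\subsection{The planar example}
Take disjoint $I,J\subset\mathbb N$ with $\#(I\cap[1,k])=\lfloor\sigma k\rfloor$ and with $J$ of density $1-\sigma-\kappa$. Let $\mathcal C$ and $\mathcal C'$ consist of the numbers in $[0,1]$ whose binary digits vanish outside $I$ and $J$ respectively. A subscript $k$ denotes truncation to $k$ digits. Then $\mathcal C$ is regular of dimension $\sigma$, and $\dH(\mathcal C+\mathcal C')=1-\kappa$.

Put $p_j=\lfloor\gamma M^j\rfloor$, $q_j=M^j-p_j$, $r_j=2^{-p_j}$ and $\delta_j=2^{-M^j}$. Let $i_j$ be the $j$-th element of $I$. Since $\sigma\gamma>(1-\sigma-\kappa)(1-\gamma)$, for all large $j$ there is an injection
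$$\iota_j:\mathcal C'_{q_j}\to\mathcal C_{p_j}\cap[2^{-i_j},2^{1-i_j}).$$
We use only these $j$. Let $A_j\subset[2^{-i_j},2^{1-i_j}]\times[-1,5]$ consist of the points
$$\big(\iota_j(c')+r_jt,\ r_j(k+(c+c')t)+z\big),$$
where $c\in\mathcal C_{q_j}$, $c'\in\mathcal C'_{q_j}$, $k\in\Z\cap[0,3/r_j]$, $t\in[\frac12,1]\cap2^{-q_j}(\Z+\mathcal C)$ and $|z|\le2\delta_j$.

The sets $A_j$ are upper $(1+\sigma)$-regular, uniformly in $j$. It is enough to check this on three ranges of scales.
\begin{itemize}
\item Above $r_j$: the set lies within $r_j$ of $\mathcal C\times\R$.
\item Between $\delta_j$ and $r_j$: an $r_j$-ball meets $O(1)$ of the pieces indexed by $(c',k)$. Each lies within $O(\delta_j)$ of a bi-Lipschitz copy of $r_j([\frac12,1]\times\mathcal C)$.
\item Below $\delta_j$: the set lies in $\delta_j(\Z+\mathcal C)\times\R$.
\end{itemize}
An $R$-ball meets $O(\log(2R/r))$ of the sets $A_j$ with $2^{-i_j}>r$, and the others lie within $2r$ of a line. Hence $A_0=\bigcup A_j$ is upper $\beta$-regular for every $\beta>1+\sigma$.

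For $a\in\mathcal C+\mathcal C'$, let $c'_j(a)$ be its $\mathcal C'$-part truncated to $q_j$ digits. Let $E_0$ be the compact set of $(a,b)\in(\mathcal C+\mathcal C')\times[0,1]$ such that
$$\operatorname{dist}\big(b+a\,\iota_j(c'_j(a)),\,r_j\Z\big)\le\delta_j\quad\text{for all }j.$$
For fixed $a$, these conditions define a Cantor set of $b$ in which each interval of length $2\delta_{j-1}$ contains $\gtrsim\delta_{j-1}/r_j$ intervals of the next generation, with gaps $\gtrsim r_j$. Its dimension is at least $\gamma-1/M$ by \cite[Example 4.6]{F03}. Marstrand's slicing inequality \cite[Corollary 7.12]{F03} gives
$$\dH E_0\ge1-\kappa+\gamma-1/M\ge2-\sigma-3\kappa.$$

Let $(a,b)\in E_0$. Take for $c+c'$ the truncation of $a$, and for $r_jk$ the point of $r_j\Z$ nearest to $b+a\iota_j(c')$. This shows that the line $y=ax+b$ meets $A_j$ above $\iota_j(c')+r_jt$ for every admissible $t$. So for $\delta_{j+1}\le\delta\le\delta_j$, the $\delta$-covering number of its intersection with $A_0$ is
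\begin{equation}\label{slice}
\gtrsim2^{q_j}(\delta_j/\delta)^\sigma\ge\delta^{-\sigma}\delta_j^{-\sigma\kappa/2}\ge\delta^{-\sigma-\sigma\kappa/(2M)}.
\end{equation}

\subsection{Lifting to spheres}
By scaling we may take $B=5S^{d-1}$. In $\R^{m+1}\times\R\times\R^{d-m-2}$, put
\begin{align*}
A'&=\{(u,x,0):|u|^2=10+2y-x^2,\ (x,y)\in A_0\},\\
E&=\{(0,a,v):|v|^2=15-2b-a^2,\ (a,b)\in E_0\}.
\end{align*}
These are bi-Lipschitz copies of $S^m\times A_0$ and $S^{d-m-3}\times E_0$. In particular $\dH E\ge d-s-3\kappa$. The squared distance between the two displayed points is $25+2(y-ax-b)$. By \eqref{slice}, every sphere of radius $5$ centered on $E$ meets $A'$ in a set of lower Minkowski dimension greater than $m+\sigma_0=s-1$.

It remains to enlarge $A'$ to a regular set of dimension $s$. Since $A'$ is upper regular with an exponent less than $s$, there is an integer $\ell$ such that, when any cube is cut into $\ell^d$ equal children, at most $\lfloor\ell^s\rfloor$ of them meet $A'$. Choose $n_k\in\{\lfloor\ell^s\rfloor,\lceil\ell^s\rceil\}$ with $n_1\cdots n_k$ comparable to $\ell^{ks}$. Start from a cube containing $A'$. At step $k$, retain $n_k$ children of each retained cube, including all those that meet $A'$. The limit set $A$ is regular of dimension $s$ and contains $A'$. Taking $3\kappa\le\eta$ completes the proof.

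\section{Proof of Theorem \ref{distance}}

Since $|\mathcal D(-\lambda)|=|\mathcal D(\lambda)|\le\|\mu\|\|\nu\|$, it suffices to prove, for large dyadic $N$, that
\begin{equation}\label{dyadic}
\int_N^{2N}|\mathcal D(\lambda)|\,d\lambda\lesssim N^{-\eta/4}\|\mu\|^{1/2}\|\nu\|^{1/2}.
\end{equation}
As $N$ is large, any implicit constant can be absorbed into one power of $N$.

A \emph{cell} is a dyadic cube of side $1/N$. An \emph{$\alpha$-set} is a union of cells meeting the unit ball that has $\lesssim(rN)^\alpha$ cells in each dyadic cube of side $r\in[1/N,1]$. Consider the unitary operators
$$\U_\lambda f(y)=\lambda^{d/2}\int e(\lambda|x-y|^2/2)f(x)\,dx.$$

\begin{proposition}\label{operator}
Let $\alpha,\beta,d$ be as in Theorem \ref{distance}. Let $E$ be an $\alpha$-set and $F$ a $\beta$-set whose cells all meet the support of $\nu$. Then for $f_1\in L^2(E)$ and $f_2\in L^2(F)$,
$$\int_N^{2N}|\langle\U_\lambda f_1,f_2\rangle|\,d\lambda\lesssim N^{\eta/4}\|f_1\|_2\|f_2\|_2.$$
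\end{proposition}

We first deduce \eqref{dyadic}. If $x,x'$ share a cell and $y,y'$ share a cell, then
$$\lambda\big(|x-y|^2-|x'-y'|^2\big)=\frac\lambda N\big(N(x-x')-N(y-y')\big)\cdot\big((x+x')-(y+y')\big).$$
So the quotient of the corresponding exponentials is a fixed smooth function of five bounded variables. Cut it off smoothly and expand it in a Fourier series, with summable coefficients $c_k$ independent of $N$. Averaging $x'$ and $y'$ over their cells gives
$$|\mathcal D(\lambda)|\le N^{-d/2}\sum_k|c_k|\,|\langle\U_\lambda f_{1,k},f_{2,k}\rangle|.$$
Here $f_{1,k}$ and $f_{2,k}$ do not depend on $\lambda$, and on each cell $Q$ they are bounded by $N^d\mu(Q)$ and $N^d\nu(Q)$ respectively.

Put $p_Q=cN^\alpha\mu(Q)$, with $c\gtrsim1$ chosen so that $p_Q\le1$. List the cells so that those in any dyadic cube are consecutive, and lay half-open intervals of lengths $p_Q$ end to end in this order. For $t\in[0,1)$, let $E_t$ be the union of the cells whose interval meets $t+\Z$. Each $E_t$ is an $\alpha$-set, and $Q\subset E_t$ with probability $p_Q$. So $f_{1,k}$ is the average of the functions $f^t=\sum_{Q\subset E_t}p_Q^{-1}f_{1,k}1_Q$, and
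$$\int_0^1\|f^t\|_2^2\,dt\lesssim N^{d-\alpha}\|\mu\|.$$
Treat $f_{2,k}$ in the same way. Proposition \ref{operator} gives \eqref{dyadic}, because $\frac\eta4-\frac d2+\frac{2d-\alpha-\beta}2=-\frac\eta4$.

\subsection{Proof of Proposition \ref{operator}}
From now on cells are closed. We use four standard facts; see \cite[Chapters 2 and 6]{TV}.
\begin{itemize}
\item (Triangle inequality) $|S_1-S_3||S_2|\le|S_1-S_2||S_2-S_3|$ for compact sets.
\item (Covering lemma) $S$ is covered by at most $|S+V|/|V|$ translates of $V-V$.
\item (Pl\"unnecke-Ruzsa) If $Z$ is a finite union of cells and $|Z-Z|\le K|Z|$, then $|kZ-lZ|\lesssim_{k,l}K^{k+l}|Z|$, where $kZ$ is the $k$-fold sumset.
\item (Balog-Szemer\'edi-Gowers) Let $K\ge2$. If a finite set $P\subset\Z^d$ has at least $(\#P)^3/K$ solutions of $p_1+p_2=p_3+p_4$, then some $P'\subset P$ has $\#P'\ge K^{-C}\#P$ and $\#(P'-P')\le K^C\#P$.
\end{itemize}

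Put $\epsilon=\eta/8$, $a=N^{\alpha-d}$ and $b=N^{\beta-d}$. Then $|E|\lesssim a$, $|F|\lesssim b$ and $1\le N^dab\le N$. The kernel of $\U_\lambda$ is symmetric, so everything in this section also applies with $E$ and $F$ interchanged.

For a function $w$, write $w_\tau(x)=w(x)e(\tau|x|^2/2)$. The kernel of $\U_\lambda w\,\U_{\lambda_1}^*$ has modulus $(\lambda\lambda_1)^{d/2}|\widehat{w_{\lambda-\lambda_1}}(\lambda y-\lambda_1y_1)|$. Estimating the Hilbert-Schmidt norm by Cauchy-Schwarz, we get
\begin{equation}\label{HS}
\|1_{F_1}\U_\lambda w\,\U_{\lambda_1}^*1_{F_2}\|^2\le|\lambda F_1|\,|\lambda_1F_2|^{1/2}\,\|\widehat{w_{\lambda-\lambda_1}}\|_4^2.
\end{equation}

\smallskip\noindent\emph{Step 1: pieces of small doubling.}
Let $E'\subset E$ be a union of cells. If $\|\widehat{1_{E'}}\|_4^4\le N^{-12}a^3$, then \eqref{HS} gives $\|1_F\U_\lambda1_{E'}\|\le1/N$, and $E'$ may be discarded. Otherwise the cells of $E'$ form at least $N^{3\alpha-12}$ additive quadruples, and Balog-Szemer\'edi-Gowers applies. Remove the resulting piece and repeat. After discarding one remainder, $E$ is partitioned into at most $N^{2C_1}$ unions of cells $E_i$ with
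$$|E_i|\ge N^{-C_1}a,\qquad|E_i-E_i|\le N^{C_1}a,$$
where $C_1\ge1$ is absolute. Do the same for $F$.

\smallskip\noindent\emph{Step 2: clusters.}
The function $\varrho(i,j)=C_1+\log_N(|E_i-E_j|/a)$ is symmetric and non-negative, satisfies the triangle inequality, and has $\varrho(i,i)\le2C_1$. Write $\mathcal B(i,R)=\{j:\varrho(i,j)\le R\}$. Let $\Gamma\ge4C_1$ be an absolute constant, fixed in Step 3. The \emph{type} of $i$ is the sequence
$$\big\lfloor\epsilon^{-1}\log_N\#\mathcal B(i,\Gamma^k)\big\rfloor,\qquad1\le k\le\lceil4C_1/\epsilon\rceil+2.$$
It is non-decreasing, with values in $[0,2C_1/\epsilon]$. There are $O(1)$ types, so we may assume that each of $f_1$ and $f_2$ is supported on pieces of a single type. There is a $k$ such that neither of these two types increases from $k$ to $k+1$. Put
$$R=\Gamma^k\le e^{C/\eta},\qquad K=N^R.$$

Among the indices of the chosen type, take a maximal family of \emph{centers} $i$ whose balls $\mathcal B(i,R)$ are disjoint. Attach every other index of that type to a center within distance $2R$. A \emph{cluster} is the union of the piece of a center and the pieces attached to it. There are at most $K$ clusters $Z$, and each satisfies
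\begin{equation}\label{cluster}
|Z|\ge a/K,\qquad|Z-Z|\le K^5a.
\end{equation}
Moreover, for each cluster $Z$,
\begin{equation}\label{neighbors}
\#\{Z_1:|Z-Z_1|\le K^{\Gamma-2}a\}\le N^\epsilon.
\end{equation}
Indeed, if $i$ and $i_1$ are the centers, the balls $\mathcal B(i_1,R)$ are disjoint and lie in $\mathcal B(i,\Gamma R)$. By the choice of $k$, each fills at least a proportion $N^{-\epsilon}$ of it. Define clusters $Z'$ of $F$ in the same way.

\smallskip\noindent\emph{Step 3: almost orthogonality.}
Call a triple $(\lambda,Z,Z')$ \emph{active} if $\|1_{Z'}\U_\lambda1_Z\|\ge K^{-2}$. The other triples contribute at most $N\cdot K^{-2}\cdot K\|f_1\|_2\|f_2\|_2$, which is acceptable. Put
$$\chi_Z=|Z|^{-1}1_{Z-Z}*1_Z.$$
Then $0\le\chi_Z\le1$, $\chi_Z=1$ on $Z$, and $\chi_Z$ is supported in $Z-Z+Z$. By Cauchy-Schwarz and Plancherel, $\|\widehat{\chi_Z}\|_1\le K^3$.

For an active triple $\mathbf t=(\lambda,Z,Z')$, let $T_{\mathbf t}=\chi_{Z'}\U_\lambda\chi_Z$. We regard it as a contraction from $\bigoplus_ZL^2(\R^d)$ to $\bigoplus_{Z'}L^2(\R^d)$ that maps the $Z$-summand to the $Z'$-summand and kills the others. Give the active triples the product of Lebesgue and counting measure. The Cotlar-Stein lemma says that
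\begin{equation}\label{cotlar}
\int|\langle T_{\mathbf t}\mathbf f_1,\mathbf f_2\rangle|\,d\mathbf t\le\|\mathbf f_1\|\|\mathbf f_2\|\sup_{\mathbf t}\int\big(\|T_{\mathbf t}T_{\mathbf t_1}^*\|^{1/2}+\|T_{\mathbf t}^*T_{\mathbf t_1}\|^{1/2}\big)\,d\mathbf t_1.
\end{equation}
With $\mathbf f_1=(f_11_Z)_Z$ and $\mathbf f_2=(f_21_{Z'})_{Z'}$, the left side dominates the contribution of the active triples.

Let $\mathbf t_1=(\lambda_1,Z_1,Z_1')$. Then $T_{\mathbf t}T_{\mathbf t_1}^*=0$ unless $Z_1=Z$. In that case \eqref{HS} gives $\|T_{\mathbf t}T_{\mathbf t_1}^*\|\le K^{-4}$ unless $\lambda-\lambda_1$ lies in
$$\mathcal R(Z)=\big\{\tau\in[-N,N]:\|\widehat{(\chi_Z^2)_\tau}\|_4^4\ge K^{-C_2}a^3\big\},$$
where $C_2$ is a suitable absolute constant. We need two further results. Write $S\prec H$ if $S$ is covered by $K^C$ translates of $H$.

\begin{lemma}\label{dual}
Let $(\lambda,Z,Z')$ be active, $G=Z-Z$ and $H=\lambda(Z'-Z')$. Then $G+G\prec G$, $H+H\prec H$ and $K^{-C}\le|G||H|\le K^C$. Moreover:
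\begin{itemize}
\item[(i)] If $\phi$ is supported in a translate of $G+Z$ and $\|\phi\|_2=1$, then for $\kappa>0$ the set $\{|\widehat\phi|\ge\kappa|G|^{1/2}\}$ is covered by $K^C\kappa^{-2}$ translates of $H$.
\item[(ii)] If $(\lambda,Z,Z_1')$ is also active, then $|Z'-Z_1'|\le K^Cb$.
\item[(iii)] $\tau G\prec H$ for every $\tau\in\mathcal R(Z)$.
\end{itemize}
The constants $C$ do not depend on $\Gamma$.
\end{lemma}

\begin{proposition}\label{revival}
If $Z$ is a cluster of $E$ or of $F$ that occurs in an active triple, then $|\mathcal R(Z)|\lesssim N^\epsilon$.
\end{proposition}

Choose $\Gamma\ge C+2$, with $C$ as in (ii). By \eqref{neighbors}, for fixed $\lambda_1$ and $Z$ there are at most $N^\epsilon$ active triples $(\lambda_1,Z,Z_1')$. Therefore
$$\int\|T_{\mathbf t}T_{\mathbf t_1}^*\|^{1/2}\,d\mathbf t_1\le N^\epsilon|\mathcal R(Z)|+NK\cdot K^{-2}\lesssim N^{2\epsilon}=N^{\eta/4}.$$
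The other term in \eqref{cotlar} is symmetric. This proves Proposition \ref{operator}, given Lemma \ref{dual} and Proposition \ref{revival}.

\subsection{Proof of Lemma \ref{dual}}
The first three assertions follow from \eqref{cluster}, Pl\"unnecke-Ruzsa and the covering lemma. Up to unimodular factors and a dilation, $\U_\lambda$ is the Fourier transform. So activity means that the Fourier transform from $L^2(Z)$ to $L^2(\lambda Z')$, a compact operator, has norm at least $K^{-2}$.

(i) We may assume that $\phi$ is supported in $G+Z$. Choose $u$ with $\|u\|_2=1$, with $\widehat u$ supported in $\lambda Z'$, and with $\int_Z|u|^2\ge K^{-4}$. Put $\Phi=K^4|u|^2*1_{G+G}$. Then $\Phi\ge0$, $\Phi\ge1$ on $G+Z$, $\int\Phi\le K^C|G|$, and $\widehat\Phi$ vanishes outside $H$. If $\xi_i-\xi_j\notin H$ for $i\ne j$, the characters $e(\xi_i\cdot x)$ are orthogonal in $L^2(\Phi\,dx)$. Bessel's inequality gives
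$$\sum_i|\widehat\phi(\xi_i)|^2\le\int\Phi\cdot\int_{G+Z}\frac{|\phi|^2}\Phi\le K^C|G|.$$
Apply this to a maximal such family in $\{|\widehat\phi|\ge\kappa|G|^{1/2}\}$.

(ii) Choose a unit vector $\phi\in L^2(Z)$ with $\int_{\lambda Z_1'}|\widehat\phi|^2\ge K^{-4}$. We have $|\widehat\phi|^2\le|G|$ and $|\lambda Z_1'|\le K^C/|G|$. Hence $|\widehat\phi|^2\ge K^{-C}|G|$ on a subset of $\lambda Z_1'$ of measure at least $K^{-C}/|G|$. By (i), some translate of $Z'-Z'$ contains a compact set $V\subset Z_1'$ with $|V|\ge K^{-C}b$. Then
$$|Z'-Z_1'|\le|Z'-V|\,|V-Z_1'|/|V|\le K^Cb.$$

(iii) Let $w=\chi_Z^2$. By Plancherel,
$$\|\widehat{w_\tau}\|_4^4=\int|J(v)|^2\,dv,\qquad J(v)=\int w(x+v)w(x)e(\tau v\cdot x)\,dx.$$
The function $J$ is supported in $G+G+G$ and bounded by $K^C|G|$. So $|J|\ge K^{-C}|G|$ on a compact set $V\subset G+G+G$ with $|V|\ge K^{-C}|G|$.

Let $S=\{|\widehat w|\ge K^{-C'}|G|\}$, a symmetric set. We have $|J(v)|\le(|\widehat w|*|\widehat w|)(\tau v)$ and $\|\widehat w\|_1\le K^6$. If $\tau v\notin S+S$, it follows that $|J(v)|\le2K^{6-C'}|G|$. So for a large absolute $C'$ we have $\tau V\subset S+S$. By (i), $S\prec H$, and hence $\tau V\prec H$. The covering lemma gives $G\prec V-V$, so $\tau G\prec H$.

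\section{Proof of Proposition \ref{revival}}

Fix an active triple containing $Z$. Let $Z'$ be the other cluster, and let $G,H$ be as in Lemma \ref{dual}. Let $\gamma\in\{\alpha,\beta\}$ be the exponent of the set containing $Z$, and put $n=\log N$. The letter $D$ stands for $CR$, where $C$ may change from line to line. Thus $K^C=e^{Dn}$, and $D\le e^{C/\eta}$ \emph{independently of $d$}.

We shall show that, at most scales, the points of $4\pi\mathcal R(Z)$ are approximate non-degenerate critical points of an entropy. Such points are isolated.

\subsection{Gaussian smoothing}
For a random vector $V$ in $\R^d$ with finite second moment, let $V_t=V+e^{-t}\zeta$, where $\zeta$ is an independent standard Gaussian. Given another random vector $V'$, put
$$M_{V|V'}(t)=e^{2t}\,\E\operatorname{Cov}(V\mid V_t,V')=\Id-\E[\xi\xi^T],\qquad\xi=\E[\zeta\mid V_t,V'].$$
We write $M_V$ when there is no $V'$. The trace of $M_V(t)$ plays the role of the dimension of $V$ at scale $e^{-t}$.

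These matrices lie between $0$ and $\Id$, and they decrease under further conditioning. The matrix $\Id-M_V(t)$ is the Fisher information matrix of $e^tV_t$. De Bruijn's identity (see \cite{GSV}) reads $\frac d{dt}I(V;V_t\mid V')=\tr M_{V|V'}(t)$. It follows that
\begin{equation}\label{gap}
\frac d{dt}I(V';V_t)=\tr(M_V-M_{V|V'})(t),\qquad\int_\R\tr(M_V-M_{V|V'})\le I(V;V').
\end{equation}
In particular, for independent $V$ and $V'$,
\begin{equation}\label{sum}
M_V\le M_{V+V'},\qquad\int_\R\tr(M_{V+V'}-M_V)\le h(V+V')-h(V).
\end{equation}
Let $H_t(V)$ be the Shannon entropy of $V$ with respect to a grid of mesh $e^{-t}$. Since $I(V;V_t)=H_t(V)+O(1)$,
\begin{equation}\label{grid}
\int_{t_1}^{t_2}\tr M_V=H_{t_2}(V)-H_{t_1}(V)+O(1).
\end{equation}

The next two lemmas are proved in the appendix. The first is an uncertainty principle at each scale. The second says that small doubling makes $M_X$ nearly a projection.

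\begin{lemma}\label{uncertainty}
Let $\psi$ be compactly supported and Lipschitz, with $\|\psi\|_2=1$. If $X$ has density $|\psi|^2$ and $Y/4\pi$ has density $|\widehat\psi|^2$, then $M_X(t)+M_Y(-t)\ge\Id$ for every $t$.
\end{lemma}

\begin{lemma}\label{projection}
Let $X,X'$ be independent and identically distributed, with finite entropy and second moment. Then
$$\int_0^n\tr(M_X-M_X^2)\le C\big(h(X+X')-h(X)+d\big).$$
\end{lemma}

\subsection{The random vectors attached to a cluster}
Let $\psi$ be $1_Z*1_{-Z}$ normalized in $L^2$. Let $X,Y$ be independent and as in Lemma \ref{uncertainty}, and write $M=M_X$.

The vector $X$ takes values in $G$. Since $\|1_Z*1_{-Z}\|_2^2\ge|Z|^4/|G|$, its density is at most $K^6|Z|^{-2}1_Z*1_{-Z}\le K^6/|Z|$. Hence $h(X+X')-h(X)\le Dn$, and a ball of radius $r\in[1/N,1]$ has probability at most $K^Cr^\gamma$. By \eqref{grid},
\begin{equation}\label{frostman}
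\int_0^t\tr M\ge\gamma t-Dn\quad(0\le t\le n),\qquad\int_0^n\tr M\le dn+\log|G|+O(1).
\end{equation}

Next, $|\widehat\psi|^2\le|G|$, so $h(Y)\ge-\log|G|$. The perimeter of $Z$ is $O(N|Z|)$, so $\|\nabla\psi\|_2\le K^C$ and $\E|Y|^2\le K^C$. Also $\|\widehat\psi\|_1=\psi(0)\le K^6|G|^{-1/2}$. By Lemma \ref{dual}(i) with $\kappa=K^{-7}$, the vector $Y/4\pi$ lies with probability at least $1-1/K$ in a set $\prec H$.

Suppose that $V$ is independent of $Y$, that $\E|V|^2\le K^C$, and that $V/4\pi$ also lies with probability at least $1-1/K$ in a set $\prec H$. Then
\begin{equation}\label{absorb}
h(Y+V)\le-\log|G|+Dn.
\end{equation}
Indeed, outside an event of probability $p\le2/K$, the sum lies in a set of measure between $1$ and $K^C/|G|$. By the Gaussian bound for entropy, that event contributes at most $\log2+\frac{pd}2\log(K^C/p)=O(1)$.

We may take $V=\zeta$ in \eqref{absorb}, because $H$ contains a unit cube and $\mathbb P(|\zeta|>n)\le1/K$. This gives $\int_{-n}^0\tr M_Y\le I(Y;Y+\zeta)\le-\log|G|+Dn$. With \eqref{frostman},
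\begin{equation}\label{saturate}
\int_0^n\tr\big(M(u)+M_Y(-u)-\Id\big)\,du\le Dn.
\end{equation}

Let $\Theta=4\pi\mathcal R(Z)$, and for $\theta\in\Theta$ put $W=Y+\theta X$. By Lemma \ref{dual}(iii) and \eqref{absorb},
\begin{equation}\label{info}
I(X;W)=h(W)-h(Y)\le Dn.
\end{equation}
Define
\begin{gather*}
P_0(u)=\Id-M_W(-u),\qquad Q_0(u)=M_{X|W}(u),\\
\Delta=\tr(M-P_0)+\tr(M-Q_0)+2\tr(M-M^2).
\end{gather*}
We have $Q_0\le M$. By \eqref{sum} and Lemma \ref{uncertainty}, $P_0(u)\le\Id-M_Y(-u)\le M(u)$. Now \eqref{gap}, \eqref{sum}, \eqref{saturate}, \eqref{info} and Lemma \ref{projection} give
\begin{equation}\label{defect}
\Delta\ge0,\qquad\int_0^n\Delta\le Dn.
\end{equation}

\subsection{Differentiating in the slope}
For $u,v\in[0,n]$ and any real $\theta$, let
$$\Psi(v,u,\theta)=h\big(e^{-v}(Y+\theta X)+\zeta,\ e^uX+\zeta'\big),\qquad\Psi_k=e^{k(u+v)}\partial_\theta^k\Psi,$$
where $\zeta,\zeta'$ are independent standard Gaussians. The following is also proved in the appendix.

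\begin{lemma}\label{derivatives}
There is a constant $C_d$ such that $|\Psi_3|\le C_d$ everywhere. For $\theta\in\Theta$ we have $\iint_{[0,n]^2}\Psi_1^2\le dDn$. Moreover, there are random symmetric matrices $0\le P,Q\le\Id$, depending on $(v,u)$, with
$$\E P\ge P_0(v)-o(1)\Id,\qquad\E Q\ge Q_0(u),\qquad\iint_{[0,n]^2}|\Psi_2-\E\tr PQ|=o(n^2),$$
uniformly in $\theta\in\Theta$ as $n\to\infty$.
\end{lemma}

For $m\in[0,n]$, put
$$\varphi_k(m,\theta)=\frac1n\int_0^m\Psi_k(m-u,u,\theta)\,du.$$
Then $e^m\partial_\theta\varphi_k=\varphi_{k+1}$ and $|\varphi_3|\le C_d$. By Cauchy-Schwarz,
\begin{equation}\label{critical}
\int_0^n\varphi_1(m,\theta)^2\,dm\le dD\qquad(\theta\in\Theta).
\end{equation}
So $\varphi_1$ is small for most $m$. To bound $\varphi_2$ from below we use Roth's theorem in the form of Varnavides \cite{V59}: for every $\kappa>0$ there is $c(\kappa)\in(0,1)$ such that every measurable $T\subset[0,n]$ with $|T|\ge\kappa n$ satisfies
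\begin{equation}\label{roth}
\iint1_T(t)1_T(u)1_T(2t-u)\,du\,dt\ge c(\kappa)n^2.
\end{equation}

\begin{lemma}\label{convex}
There is $c_0\in(0,1)$, depending only on $d$, such that for every $\theta\in\Theta$ the set $\mathcal M(\theta)=\{m\in[0,n]:\varphi_2(m,\theta)<c_0\}$ satisfies
$$\int_{\mathcal M(\theta)}\tr M(m/2)\,dm\le Dn.$$
\end{lemma}

\begin{proof}
Let $\mathcal V$ be a finite $10^{-3}$-net in $S^{d-1}$. Put $\kappa=1/(d\,\#\mathcal V)$ and $c_0=c(\kappa)/4$. For $\omega\in\mathcal V$, let
$$T_\omega=\{t:2t\in\mathcal M(\theta),\ \langle P_0(t)\omega,\omega\rangle\ge0.98,\ \langle Q_0(t)\omega,\omega\rangle\ge0.98\}.$$
Suppose that $u,v\in T_\omega$. Then $\E|\omega-P\omega|^2\le\E\langle(\Id-P)\omega,\omega\rangle\le\frac1{16}$, and likewise for $Q$. Since $\langle P\omega,Q\omega\rangle\ge1-|\omega-P\omega|-|\omega-Q\omega|$, we get
$$\E\tr PQ\ge\E\tr P^2Q^2\ge\E\langle P\omega,Q\omega\rangle^2\ge\tfrac14.$$
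For all other $u,v$ we have $\tr PQ\ge0$. If $|T_\omega|\ge\kappa n$, then Lemma \ref{derivatives} and \eqref{roth} give
$$\frac{c_0n}2\ge\int_{T_\omega}\varphi_2(2t,\theta)\,dt\ge c_0n-o(n),$$
which is false for large $n$. So the union of the sets $T_\omega$ has measure at most $n/d$, and the integral of $\tr M$ over it is at most $n$.

Now $\tr\big(M(2\Id-P_0-Q_0)\big)\le\Delta$. If $\tr M(t)>100\Delta(t)$, then the quadratic form $2\Id-P_0(t)-Q_0(t)$ is at most $0.01$ on some unit eigenvector of $M(t)$. It is then at most $0.02$ on some $\omega\in\mathcal V$. Hence $\tr M(t)\le100\Delta(t)$ whenever $2t\in\mathcal M(\theta)$ and $t$ lies in no $T_\omega$. The lemma follows from \eqref{defect}.
\end{proof}

\subsection{Degenerate scales are rare}
Let $L\ge\max\{d,6/\epsilon\}$ be a large constant, independent of $N$. Consider the blocks $I_j=[jL,(j+1)L]$ contained in $[0,n]$. Call $I_j$ \emph{flat} for $\theta$ if $|I_j\setminus\mathcal M(\theta)|<1$.

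\begin{lemma}\label{flat}
For every $\theta\in\Theta$, the flat blocks have total length at most $\epsilon n/2$.
\end{lemma}

\begin{proof}[Proof in case (a)]
Let $\Omega$ be the set of $t$ such that $2t$ lies in a flat block. By Lemma \ref{convex} and $L\ge d$, we have $\int_\Omega\tr M\le Dn$. We claim that
\begin{equation}\label{regular}
\int_\Omega\tr M\ge\min\{\beta,d-\beta\}\,|\Omega|-Dn.
\end{equation}
Since $D\le e^{C/\eta}$, this gives $|\Omega|\le\epsilon n/4$ when $C_*$ is large, as required.

Let $V$ be independent of $X,Y$ and uniform on whichever of $Z,Z'$ lies in $F$. The set $F$ lies within $O(1/N)$ of an upper $\beta$-regular set. So \eqref{grid} gives
\begin{equation}\label{upperreg}
\int_J\tr M_V\le\beta|J|+O(1)
\end{equation}
for every interval $J\subset[0,n+4]$. We take $L$ larger than this $O(1)$ term. Both $\Omega$ and $[0,n]\setminus\Omega$ are unions of at most $n/L+1$ intervals, so on either set these terms add up to at most $2n$.

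Suppose that $Z\subset F$. Then $h(X+V)-h(V)\le\log(|G+Z|/|Z|)\le Dn$. By \eqref{sum} and \eqref{upperreg},
$$\int_{[0,n]\setminus\Omega}\tr M\le\int_{[0,n]\setminus\Omega}\tr M_{X+V}\le\beta(n-|\Omega|)+Dn.$$
Subtracting this from the lower bound in \eqref{frostman}, where $\gamma=\beta$, gives \eqref{regular}.

Suppose that $Z'\subset F$, and put $V'=4\pi\lambda V$. Then $h(V')\ge-\log|G|-Dn$, so $h(Y+V')-h(V')\le Dn$ by \eqref{absorb}. Also $M_{V'}(-u)=M_V(\log(4\pi\lambda)-u)$. By \eqref{sum} and \eqref{upperreg},
$$\int_\Omega\tr M_Y(-u)\,du\le\int_\Omega\tr M_{Y+V'}(-u)\,du\le\beta|\Omega|+Dn.$$
Lemma \ref{uncertainty} now gives \eqref{regular}.
\end{proof}

\begin{proof}[Proof in case (b)]
Put $f=d^{-1}\tr M$ and $\mathcal M=\mathcal M(\theta)$. Since $\tr\big((\Id-P)(\Id-Q)\big)\ge0$ and $\tr PQ\ge0$,
$$\E\tr PQ\ge d\big(f(u)+f(v)-1\big)_+-\Delta(u)-\Delta(v)-o(1).$$
Integrate over the region $u+v\in\mathcal M$. By Lemma \ref{derivatives}, \eqref{defect} and the definition of $\mathcal M$,
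$$\int_{\mathcal M}\int_0^m\big(f(u)+f(m-u)-1\big)_+\,du\,dm\le Dn^2/d.$$
Since $\gamma\ge d/2$, \eqref{frostman} gives $\int_0^m(f(u)+f(m-u)-1)\,du\ge-Dn/d$ for every $m$. Hence also
\begin{equation}\label{negative}
\int_{\mathcal M}\int_0^m\big(1-f(u)-f(m-u)\big)_+\,du\,dm\le Dn^2/d.
\end{equation}
Suppose that $|\mathcal M|\ge\epsilon n/4$. If $d$ is large, Lemma \ref{convex} shows that $T=\{t:2t\in\mathcal M,\ f(t)\le\frac14\}$ has measure at least $\epsilon n/10$. By \eqref{roth}, the left side of \eqref{negative} is then at least $c(\epsilon/10)n^2$. This is impossible for $d\ge d_0(\eta)$. So $|\mathcal M|<\epsilon n/4$, and $\mathcal M$ fills at least half of each flat block.
\end{proof}

\subsection{Counting}
Call $I_j$ \emph{good} for $\theta$ if it is not flat and $\int_{I_j}\varphi_1(m,\theta)^2\,dm\le n^{-1/2}$. By Lemma \ref{flat} and \eqref{critical}, the other blocks have total length at most $\epsilon n/2+o(n)$. Split $\Theta$ into at most $2^{n/L}$ classes according to the set of good blocks.

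Let $I_j$ be good for both $\theta$ and $\theta'$. Since $|I_j\setminus\mathcal M(\theta)|\ge1$, there is $m\in I_j$ with
$$\varphi_2(m,\theta)\ge c_0,\qquad\varphi_1(m,\theta)^2+\varphi_1(m,\theta')^2\le2n^{-1/2}.$$
With $x=e^{-m}|\theta-\theta'|$, Taylor's formula for $\varphi_1$ gives
$$c_0x\le2n^{-1/4}+C_dx^2.$$
Put $r_j=c_0e^{jL}/(2C_d)$. If $|\theta-\theta'|\le r_j$, then $C_dx\le c_0/2$, and so $x\le4n^{-1/4}/c_0$. For large $n$ this forces $|\theta-\theta'|\le r_{j-1}$.

Now cover a class by intervals of length $r_j$, starting with $O(1)$ intervals at the largest $j$. On passing from $r_j$ to $r_{j-1}$, the number of intervals does not increase if $I_j$ is good. Otherwise it grows by a factor at most $2e^L$. Since $r_0=O(1)$ and $L\ge6/\epsilon$,
$$|\Theta|\lesssim4^{n/L}e^{\epsilon n/2+o(n)}\lesssim N^\epsilon.$$
This proves Proposition \ref{revival}, and with it Theorem \ref{distance}.

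\section{Appendix}

\subsection{Proof of Lemma \ref{uncertainty}}
Dilating $\psi$ replaces $(X,Y)$ by $(e^tX,e^{-t}Y)$, so we may take $t=0$. Let $\gamma_d$ be the standard Gaussian density, and put
$$\Phi(x,y)=(4\pi)^{-d/2}\int\psi(z)\,\gamma_d(z-x)^{1/2}e^{-iz\cdot y/2}\,dz,\qquad p=|\Phi|^2.$$
By Plancherel, $p$ is a probability density whose marginals are the laws of $X+\zeta$ and $Y+\zeta$, and all derivatives of $\Phi$ are in $L^2$. Moreover $\Phi$ is $e^{-|x|^2/4}$ times an entire function of $x-iy$.

Fix a unit vector $\omega$. Let $\nabla_\omega=(\omega\cdot\nabla_x,\omega\cdot\nabla_y)$, and let $\Delta_\omega$ be the corresponding two-dimensional Laplacian. Off the null set where $p=0$ we have $\Delta_\omega\log p=-1$, that is, $|\nabla_\omega p|^2/p=\Delta_\omega p+p$. Hence $\int|\nabla_\omega p|^2/p=1$. By Cauchy-Schwarz, passing to a marginal does not increase Fisher information. Therefore
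$$\langle(\Id-M_X(0))\omega,\omega\rangle+\langle(\Id-M_Y(0))\omega,\omega\rangle\le1.$$

\subsection{Proof of Lemma \ref{projection}}
Fix $t$ and put $c=\log\sqrt2$. Write $\zeta=(\zeta_1+\zeta_2)/\sqrt2$, with $\zeta_1,\zeta_2$ independent standard Gaussians. Define
\begin{align*}
\xi_0&=\E[\zeta\mid X+X'+e^{-t}\zeta],&\xi_1&=\E[\zeta\mid X+e^{-t}\zeta],\\
\xi_2&=\E[\zeta\mid X'+e^{-t}\zeta],&\xi_3&=\E[\zeta\mid X+e^{-t-c}\zeta_1,\ X'+e^{-t-c}\zeta_2].
\end{align*}
Conditioning also on $X'$ does not change $\xi_1$, and similarly for $\xi_2$. So $\xi_0$ is a conditional expectation of each of the other three, and
\begin{align*}
a(t)&:=\E|\xi_1-\xi_0|^2=\E|\xi_2-\xi_0|^2=\tr\big(M_{X+X'}(t)-M_X(t)\big),\\
b(t)&:=\E|\xi_3-\xi_0|^2=\tr\big(M_{X+X'}(t)-M_X(t+c)\big).
\end{align*}

Let $\phi(\zeta)=\E[\xi_1\mid\zeta]$. Given $\zeta$, the vectors $\xi_1$ and $\xi_2$ are independent and identically distributed. So $\E|\xi_1-\phi|^2=\frac12\E|\xi_1-\xi_2|^2\le2a$, and hence $\E|\phi-\xi_3|^2\le C(a+b)$. Conditioning on $(\zeta_1,\zeta_2)$, we see that $\phi(\zeta)$ is within squared distance $C(a+b)$ of the space of functions $\phi'(\zeta_1)+\phi''(\zeta_2)$.

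Expand $\phi=\sum_{k\ge1}\phi_k$ into Hermite components. Since $\E[\phi_k(\zeta)\mid\zeta_i]=2^{-k/2}\phi_k(\zeta_i)$, that squared distance equals $\sum_k(1-2^{1-k})\E|\phi_k|^2$. Thus $\E|\xi_1-\phi_1|^2\le C(a+b)$. Now $\phi_1=J\zeta$, where $J=\E[\xi_1\zeta^T]=\E[\xi_1\xi_1^T]=\Id-M_X(t)$. Therefore
$$\tr(M_X-M_X^2)(t)=\tr(J-J^2)=\E|\xi_1-J\zeta|^2\le C(a(t)+b(t)).$$
Finally, $\int_0^na\le h(X+X')-h(X)$ by \eqref{sum}, and $\int_0^nb\le\int_0^na+cd$.

\subsection{Proof of Lemma \ref{derivatives}}
Write $W=Y+\theta X$. Let $p(y,x)$ be the density of $(e^{-v}W+\zeta,e^uX+\zeta')$, and let $\ell=\log p$. Functions of $(y,x)$ are evaluated at this random point. Each quotient of a derivative of $p$ by $p$ is the conditional expectation of a polynomial in the noise $(\zeta,\zeta')$. So every moment of every derivative of $\ell$ is bounded, independently of $u,v,\theta$ and of the law of $(X,Y)$. The same holds if the covariance $\Sigma$ of the noise is near the identity. These bounds justify the differentiations and integrations by parts below.

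If $\Sigma$ varies with a parameter, then $\dot p=\frac12\tr(\dot\Sigma\nabla^2p)$. This gives the standard formulas (see \cite{PP09})
\begin{equation}\label{heat}
\dot h=-\tfrac12\E\tr(\dot\Sigma\nabla^2\ell),\qquad
\ddot h=-\tfrac12\E\tr(\ddot\Sigma\nabla^2\ell)-\tfrac12\E\tr\big((\dot\Sigma\nabla^2\ell)^2\big).
\end{equation}
The third derivative is likewise the expectation of a polynomial in the derivatives of $\ell$. Put
\begin{gather*}
\sigma=\nabla_y\ell=-\E[\zeta\mid W_{-v},X_u],\qquad\sigma'=\nabla_x\ell=-\E[\zeta'\mid W_{-v},X_u],\\
\Lambda=\nabla_y\nabla_x\ell,\qquad\rho(v,u)=2\,\E\|\Lambda\|_{HS}^2.
\end{gather*}

\smallskip\noindent\emph{Step 1: derivatives in $\theta$.}
Replacing $\theta$ by $\theta+se^{u+v}$ adds $se^uX$ to the first coordinate. The shear $(y,x)\mapsto(y-sx,x)$ preserves entropy. It removes this term and changes the noise to $(\zeta-s\zeta',\zeta')$, whose covariance is
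$$\Sigma=\begin{pmatrix}(1+s^2)\Id&-s\,\Id\\-s\,\Id&\Id\end{pmatrix}.$$
Hence $|\Psi_3|\le C_d$, and by \eqref{heat},
$$\Psi_1=\E\tr\Lambda,\qquad\Psi_2=\E|\sigma|^2-\E\tr(\nabla_y^2\ell\,\nabla_x^2\ell)-\E\tr\Lambda^2.$$
In particular $\Psi_1^2\le d\rho/2$. Integration by parts in $y_i$ gives
$$\E[\partial_{y_i}\sigma_j\,\partial_{x_i}\sigma_j']=-\E[\sigma_i\sigma_j\,\partial_{x_i}\sigma_j']-\E[\sigma_j\,\partial_{x_j}\Lambda_{ii}].$$
Integrate both terms by parts in $x$. We obtain $\E[\sigma_i\sigma_j\sigma_i'\sigma_j']$, plus terms that contain an entry of $\Lambda$ as a factor. By Cauchy-Schwarz,
\begin{equation}\label{second}
\Psi_2=\E|\sigma|^2-\E(\sigma\cdot\sigma')^2+O(\rho^{1/2}).
\end{equation}

\smallskip\noindent\emph{Step 2: $\rho$ is small on average.}
Now let $\theta\in\Theta$. Scale the two blocks of $\Sigma$ separately and polarize \eqref{heat}. The entropies of the marginals have no mixed derivative, so for all real $t,u$,
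\begin{equation}\label{density}
\partial_t\partial_uI(W_t;X_u)=\rho(-t,u).
\end{equation}
The function $I(W_t;X_u)$ is non-negative, increasing in both variables, and at most $I(W;X)$. By \eqref{info}, $\iint_{\R^2}\rho\le Dn$. This proves the bound on $\Psi_1$.

Let $k=\log n$. Realize $W^*=W_{-v-k}$ and $X^*=X_{u-k}$ by adding further independent noise to $W_{-v}$ and $X_u$. Put
$$\tilde\sigma=-\E[\zeta\mid W_{-v},X^*],\qquad\tilde\sigma'=-\E[\zeta'\mid W^*,X_u].$$
These are conditional expectations of $\sigma$ and $\sigma'$. By \eqref{gap}, \eqref{density} and the chain rule for mutual information,
\begin{gather*}
\E|\sigma-\tilde\sigma|^2=\int_{u-k}^u\rho(v,u')\,du',\qquad\E|\sigma'-\tilde\sigma'|^2=\int_v^{v+k}\rho(v',u)\,dv',\\
\mathcal I:=I(W_{-v};X_u\mid W^*,X^*)=\int_v^{v+k}\!\!\int_{u-k}^u\rho.
\end{gather*}
Each of these three quantities, and $\rho$ itself, has average $O(k^2/n)=o(1)$ over $(v,u)\in[0,n]^2$. So we may replace $\sigma,\sigma'$ by $\tilde\sigma,\tilde\sigma'$ in \eqref{second}, with an error of average $o(1)$.

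\smallskip\noindent\emph{Step 3: conditional independence.}
Put
$$\tilde P=\E[\tilde\sigma\tilde\sigma^T\mid W^*,X^*],\qquad\tilde P'=\E[\tilde\sigma'\tilde\sigma'^{\,T}\mid W^*,X^*].$$
Compare the law of $(W_{-v},X_u,W^*,X^*)$ with the law that makes the first two variables conditionally independent given the last two, with the same conditional marginals. By Pinsker's inequality, their total variation distance is $O(\mathcal I^{1/2})$. The variable $(\tilde\sigma\cdot\tilde\sigma')^2$ has bounded second moment under both laws. Hence
$$\E(\tilde\sigma\cdot\tilde\sigma')^2=\E\tr\tilde P\tilde P'+O(\mathcal I^{1/4}).$$
It follows that $\Psi_2=\E\tr\big(\tilde P(\Id-\tilde P')\big)$, up to an error whose absolute value has average $o(1)$. Since the matrices $M_{V|V'}$ decrease under conditioning,
$$\E\tilde P=\Id-M_{W|X^*}(-v)\ge P_0(v),\qquad\Id-\E\tilde P'=M_{X|W^*}(u)\ge Q_0(u).$$

It remains to bring the matrices below $\Id$. Let $\zeta^*$ be the standardized total noise in $W^*$. Then $\zeta=e^{-k}\zeta^*+(1-e^{-2k})^{1/2}\zeta^0$, where $\zeta^0$ is a standard Gaussian independent of $(\zeta^*,W^*,X^*)$. So
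$$0\le\tilde P\le\E[\zeta\zeta^T\mid W^*,X^*]\le\Id+e^{-2k}\,\E[\zeta^*\zeta^{*T}\mid W^*,X^*],$$
and similarly for $\tilde P'$. Truncating the eigenvalues of $\tilde P$ and $\tilde P'$ at $1$ therefore changes them by $O(e^{-2k})$ in $L^2$. Call the results $P$ and $P'$, and put $Q=\Id-P'$. These matrices have the required properties.

\end{document}
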